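\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\X{\mathbb{X}}
\def\dr{\mathrm{d}}
\def\V{\mathcal{V}}
\def\E{\mathcal{E}}
\def\N{\mathcal{N}}
\def\G{\mathcal{G}}
\def\M{\mathcal{M}}
\def\Mh{\widehat{\mathcal{M}}}
\def\Pb{\overline{\mathcal{P}}}
\def\Sb{\overline{\mathcal{S}}}
\def\bphi{\pmb{\varphi}}
\def\uxi{\underline{\xi}}
\def\ee{\mathfrak{e}}

\begin{document}

\title[Massless Vlasov fields on subextremal Kerr--Newman]{Relatively non-degenerate integrated decay estimates of all orders for massless Vlasov fields on subextremal Kerr--Newman spacetimes}
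\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an integrated local energy decay estimate without relative degeneration for the massless Vlasov equation on every subextremal Kerr--Newman black hole, at every order of differentiability. Such an estimate was known at first order on Schwarzschild, by work of Bigorgne and Velozo Ruiz. The energy is a weighted Sobolev norm based on $L^1$. It is built from the vector fields tangent to the manifold of past-trapped null geodesics and from one stationary commutator, and it controls derivatives of the energy-momentum tensor in all directions, up to the event horizon and null infinity.

We deduce polynomial and exponential decay of the energy and of every derivative of the energy-momentum tensor. On Kerr we reach every exponential rate below the smallest Lyapunov exponent of the photon region, and we show that no larger rate is possible.
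\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns a gas of non-interacting massless particles outside a Kerr--Newman black hole $(\mathcal S,g)$ of mass $M$, specific angular momentum $a$ and charge $Q$. The only condition on the parameters is subextremality,
$$a^2+Q^2<M^2.$$
The gas is described by a function $f$ on the \emph{null-shell} $\mathcal P\subset T^*\mathcal S$, the bundle of non-zero future-directed null covectors. It solves the \emph{massless Vlasov equation}
\begin{equation}\label{vlasov}
\X_g(f)=0,
\end{equation}
where $\X_g$ is the geodesic spray. Its \emph{energy-momentum tensor} is
$$\mathrm T[f]_{\mu\nu}(x)=\int_{\mathcal P_x}f\,p_\mu p_\nu\,\dr\mu_{\mathcal P_x}.$$
This tensor is the source term of the massless Einstein--Vlasov system. A stability theory of black holes for that system therefore needs decay of $\mathrm T[f]$ and of many of its derivatives.

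The main obstacle is trapping. Because of it, an integrated local energy decay estimate (ILED) usually has a bulk term that is weaker than its boundary term near the photon region. An ILED is \emph{without relative degeneration} when the two terms are the same norm, apart from a weight at infinity. Bigorgne and Velozo Ruiz \cite{BV} proved the first such estimate for \eqref{vlasov}, on Schwarzschild and for a first order norm. We prove one in the whole subextremal range and at all orders.

\subsection{Previous work on massless Vlasov fields outside black holes}

\subsubsection{Spherically symmetric backgrounds}
On Schwarzschild, Bigorgne \cite{B} obtained superpolynomial decay of $\mathrm T[f]$ from a relatively degenerate ILED and the $r^p$-method of \cite{DR10}. Velozo Ruiz \cite{VR} obtained exponential decay for compactly supported data, as part of a non-linear stability theorem in spherical symmetry. Weissenbacher \cite{W} treated Reissner--Nordstr\"om, with exponential decay in the subextremal case and polynomial decay in the extremal case. The main theorem of \cite{BV} is the estimate
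\begin{equation}\label{BVest}
\sup_{\tau\ge0}\E[f](\tau)+\int_0^\infty\E\big[r^{-1}\log^{-2}(2+r)f\big](\tau)\,\dr\tau\lesssim\E[f](0)
\end{equation}
on Schwarzschild, for a weighted $W^{1,1}$ norm $\E$ that controls the radial derivative of $\mathrm T[f]$. Higher order versions are mentioned there but not proved, and the exponential rate derived from \eqref{BVest} is not quantified.

\subsubsection{Rotating backgrounds}
Andersson, Blue and Joudioux \cite{ABJ} proved energy boundedness and an ILED on Kerr for $|a|\ll M$. Their estimate degenerates at the horizon and at the trapped set, and it gives no pointwise decay. We know of no earlier decay theorem for \eqref{vlasov} in the full range $|a|<M$.

The null geodesic flow itself is well understood. Trapping is normally hyperbolic on Kerr \cite{WZ,D}; see \cite{PO,CM} for the geometry of the trapped sets of Kerr--Newman. For wave equations, relatively non-degenerate estimates are due to Holzegel--Kauffman \cite{HK} and Mavrogiannis \cite{M23,M25}.

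\subsection{The main results}

We normalise $M=1$ and set
$$\Delta=r^2-2r+a^2+Q^2,\quad d=\sqrt{1-a^2-Q^2},\quad r_+=1+d,\quad \kappa=\frac{d}{r_+^2+a^2},\quad \rho^2=r^2+a^2\cos^2\theta .$$
Thus $\kappa$ is the surface gravity. The constants in $\lesssim$ and $\sim$ may depend on the black hole, on the exponents in the statement and on the auxiliary choices made below. They never depend on $f$, on time or on the geodesic under consideration.

\subsubsection{The foliation}
We use coordinates $(\tau,y=1/r,\omega)$ on the conformal compactification $\Sb=\R\times[0,1/r_+]\times\mathbb S^2$ of the exterior. The level sets $\Sigma_\tau$ of $\tau$ are spacelike and join the event horizon $\mathcal H^+$ to null infinity $\mathcal I^+$. With $\pi:\mathcal P\to\mathcal S$ the projection, the flux of a function $F$ on $\mathcal P$ is
$$\mathbb E[F](\tau)=\int_{\pi^{-1}(\Sigma_\tau)}|p(n_{\Sigma_\tau})|\,|F|\,\dr\mu_{\Sigma_\tau}\dr\mu_{\mathcal P_x}.$$
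By a \emph{solution} we mean a smooth solution of \eqref{vlasov} over $\{\tau\ge0,\ r_+\le r<\infty\}$. It need not have a sign.

\subsubsection{Weights and commutators}
The following objects are defined in Sections \ref{S2}--\ref{S4}. All are stationary.
\begin{itemize}
\item $p_N=p(N)$, where $N$ is timelike up to $\mathcal H^+$ and equal to $\partial_t$ for large $r$.
\item A weight $w$ with $1\le w\lesssim r$, and $\ell=1+w^2/r$. On Schwarzschild and for large $r$, they satisfy $w^2\sim1+r^2|p_v/p_t|$ and $\ell\sim 1+r|p_v/p_t|$.
\item The trapped set $\Gamma$, the hypersurface $\Gamma_-\subset\mathcal P$ of past-trapped null geodesics, and a bounded weight $\bphi$ comparable to the distance to $\Gamma_-$.
\item The Lie algebra $\V$ of vector fields tangent to $\Gamma_-$, with suitable weights at infinity. We write $J_kf$ for the sum of the $|Z_1\cdots Z_jf|$, $0\le j\le k$, where the $Z_i$ range over a finite generating family of $\V$.
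\item A commutator $V\in\V$, which points in the unstable direction at $\Gamma$.
\end{itemize}
We denote by $\nu_{\min}>0$ the smallest Lyapunov exponent of the trapped null geodesics, given by \eqref{nubar}. On Schwarzschild, $\nu_{\min}=1/(3\sqrt3)$.

\subsubsection{The energy fluxes}
Fix $0<\delta<1$. For an integer $k\ge0$ and a weight $m\geq 0$, put
\begin{equation}\label{energy}
\N_kf=J_kf+J_k(Vf)+\bphi^{\delta}J_{k+1}f,\qquad \E_k[f;m]=\mathbb E\big[m\,p_N\,\N_kf\big],\qquad \E_k[f]=\E_k[f;1].
\end{equation}
No weight in \eqref{energy} is singular at the trapped set.

\subsubsection{Statement of the main results}

\begin{theorem}[ILED without relative degeneration]\label{main}
Let $a^2+Q^2<1$, $k\ge0$ and $0<\delta<1$. Every solution $f$ satisfies
\begin{equation}\label{iled}
\sup_{\tau\ge0}\E_k[f](\tau)+\int_0^\infty\E_k\big[f;w^{-1}\log^{-2}(2+w)\big](\tau)\,\dr\tau\lesssim\E_k[f](0).
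\end{equation}
Moreover, for every $\beta>0$,
\begin{equation}\label{iledb}
\sup_{\tau\ge0}\E_k[f;w^\beta](\tau)+\int_0^\infty\E_k\big[f;w^{\beta-1}\big](\tau)\,\dr\tau\lesssim\E_k[f;w^\beta](0).
\end{equation}
\end{theorem}

As $w\lesssim r$, the bulk weight in \eqref{iled} dominates the one in \eqref{BVest}. By the Leibniz rule it can also be placed inside the derivatives.

\begin{corollary}[Decay of the energy flux]\label{cordecay}
Let $\beta,n\ge0$ be real and let $0<\nu<\min(\delta\nu_{\min},\kappa)$. There is $B>0$ such that, for all solutions and all $\tau\ge0$,
$$\E_k[f;w^\beta](\tau)\lesssim\langle\tau\rangle^{-n}\,\E_k[f;w^\beta\ell^n](0),\qquad\quad \E_k[f;w^\beta](\tau)\lesssim e^{-\nu\tau}\,\E_k[f;w^\beta e^{B\ell}](0).$$
\end{corollary}

\begin{corollary}[Decay of the energy-momentum tensor]\label{corT}
Let $X_1,\dots,X_j,U_1,U_2$ be smooth stationary vector fields on $\Sb$, and set $F=X_1\cdots X_j\big(\rho^2\,\mathrm T[f](U_1,U_2)\big)$. Then
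$$\int_{\Sigma_\tau}|F|\,\dr y\,\dr\omega\lesssim\E_j[f;w^{j+2}](\tau),\qquad \sup_{\Sigma_\tau}|F|\lesssim\E_{j+3}[f;w^{j+3}](\tau),\qquad\sup_{\Sigma_\tau}r^2\big|\mathrm T[f]_{NN}\big|\lesssim\E_3[f](\tau).$$
In particular, for compactly supported data, $\sup_{\Sigma_\tau}|F|=O(e^{-\nu\tau})$ for every $j$ and every $\nu<\min(\nu_{\min},\kappa)$.
\end{corollary}

\begin{proposition}[Optimality of the rate]\label{sharp}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $f\ge0$ be a solution that is positive on $\Gamma\cap\{\tau=0,\ p_t=-1\}$, and let $\nu>\nu_{\min}$. Then $\mathbb E[p_Nf](\tau)$ and $\sup_{\Sigma_\tau}r^2\mathrm T[f]_{NN}$ are bounded below by a positive multiple of $e^{-\nu\tau}$.
\item If $Q=0$, then $\nu_{\min}<\kappa$. On every subextremal Kerr spacetime, the range of rates in Corollary \ref{corT} is therefore optimal up to the endpoint.
\end{enumerate}
\end{proposition}

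\begin{remark}
For $a=Q=0$, the norm $\E_0$ has the same structure as the norm in \eqref{BVest}: it contains $f$, one undamped derivative in the unstable direction, and other derivatives damped by a power of the distance to $\Gamma_-$. The two norms are not identical. Ours contains all derivatives tangent to $\Gamma_-$, has different weights at infinity and is taken on a hyperboloidal foliation. Also, the commutator of \cite{BV} depends on time through the solution of a transport equation, whereas $V$ is stationary and its correction is given by a quadrature. We do not treat extremal black holes, the endpoint rate or the non-linear problem.
\end{remark}

\subsection{Difficulties of the problem}

Three features of the Schwarzschild argument are lost.
\begin{enumerate}[label=(\alph*)]
\item In \cite{BV}, angular derivatives come from the rotations, which commute with $\X_g$. When $a\neq0$ only one rotation is a symmetry. The flow on $\Gamma$ has shear, so that derivatives of $f$ along $\Gamma$ can grow in time.
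\item In the ergoregion $p_t$ has no sign, and the functions that describe trapping are only defined for non-superradiant momenta.
\item The commuted system of \cite{BV} is not triangular, and it is closed by comparing explicit constants. Such a comparison is not available uniformly in $a$ and $k$.
\end{enumerate}

\subsection{Ideas and strategy of the proof}

\subsubsection{Step 1: a compact phase space}
We quotient $\mathcal P$ by time translations and dilations, and blow up the generators of $\mathcal I^+$. The flow then lives on a compact manifold with corners. It has two repellers (the generators of $\mathcal H^+$ and the radially incoming directions at infinity) and one saddle, $\Gamma$. Every orbit spends a bounded time away from these three sets, so only local estimates near each of them are needed. The sign of $p_t$ plays no role near the horizon, which settles (b).

\subsubsection{Step 2: derivatives tangent to $\Gamma_-$}
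Near $\Gamma$, derivatives in $\V$ of any order grow more slowly than any exponential. Since $\Gamma_-$ is transverse to the fibres of $\mathcal P$, they suffice to differentiate $\mathrm T[f]$ in every direction. The weight $\bphi^\delta$ decays exponentially near $\Gamma$ and absorbs their growth.

\subsubsection{Step 3: the commutator}
We construct $V$ so that $[\X_g,V]$ is a negative multiple of $V$, up to an error that vanishes on $\Gamma_-$ \emph{as an element of $\V$}. The commuted system is then triangular at all orders, which settles (c).

\subsubsection{Step 4: a Hardy inequality}
The term $J_kf$ carries no decaying weight. A Hardy inequality along $V$ bounds its product with a negative power of the distance to the future-trapped geodesics. This singular weight also decays exponentially along the flow. Together with Step 2, this settles (a).

\subsubsection{Origin of the ideas}
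The defining functions $\varphi_\pm$ and the rate $\nu_{\min}$ are those of Dyatlov \cite{D}. Commuting \eqref{vlasov} with a corrected projection of the symplectic gradient of $\varphi_-$, and damping other derivatives by a power of $\varphi_-$, are ideas of \cite{BV}. Weights that are singular at trapping appear in \cite{B,BV}. For $a=Q=0$, our time function is the hyperboloidal one of \cite{M23,BV}. The treatment of the horizon is the redshift effect \cite{DR09}, in the dynamical form of \cite{Va}. Blow-ups and Lie algebras of tangent vector fields follow Melrose \cite{Me}. Norms that separate stable from unstable directions are standard for hyperbolic flows \cite{GL,DG}, and estimates of derivatives of Vlasov fields along orbits were used in \cite{T,VR}. The proofs below use only the standard form of the metric and Liouville's theorem.

\subsection{Structure of the article}
\begin{itemize}
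\item \textbf{Section \ref{S2}} sets up the phase space and describes the flow near $\mathcal H^+$ and $\mathcal I^+$.
\item \textbf{Section \ref{S3}} introduces the trapping weights and describes the global dynamics.
\item \textbf{Section \ref{S4}} constructs $\V$ and $V$.
\item \textbf{Section \ref{S5}} estimates $\N_kf$ along pieces of orbits.
\item \textbf{Section \ref{S6}} proves Theorem \ref{main}.
\item \textbf{Section \ref{S7}} proves Corollary \ref{cordecay} and Proposition \ref{sharp}.
\item \textbf{Section \ref{S8}} proves Corollary \ref{corT}.
\end{itemize}

\section{Preliminaries}\label{S2}

\subsection{The geodesic flow of Kerr--Newman}

The symplectic gradient of $F$ is $\X_F=\partial_{p_\mu}F\,\partial_{x^\mu}-\partial_{x^\mu}F\,\partial_{p_\mu}$. It satisfies $\X_{F_1}F_2=-\X_{F_2}F_1$ and $[\X_{F_1},\X_{F_2}]=\X_{\X_{F_1}F_2}$. In Boyer--Lindquist coordinates, write $p=-E\,\dr t+p_r\dr r+p_\theta\dr\theta+L\,\dr\phi$. Then
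\begin{equation}\label{HBL}
2H:=\rho^2g^{-1}(p,p)=\Delta p_r^2-\frac{P^2}{\Delta}+\mathcal C,\qquad P=(r^2+a^2)E-aL,\qquad\mathcal C=p_\theta^2+\Big(\frac{L}{\sin\theta}-aE\sin\theta\Big)^2 .
\end{equation}
We set $\X=\X_H$ and denote derivatives along $\X$ by a dot. On $\mathcal P$ we have $\X=\rho^2\X_g$, so \eqref{vlasov} reads $\X f=0$. The quantities $E$, $L$ and $\mathcal C$ are conserved. For $r>r_+$, the vector $(r^2+a^2)\partial_t+a\partial_\phi$ is future-directed and timelike, so $P>0$ on $\mathcal P$ there. When $E\ne0$,
$$P=E(r^2-c),\qquad c:=aL/E-a^2 .$$

\begin{lemma}\label{pot}
Let $c<r_+^2$. The function $W_c=(r^2-c)^2/\Delta$ has a unique critical point $r_c$ in $(r_+,\infty)$, and it is a non-degenerate minimum. The map $c\mapsto r_c$ is a decreasing diffeomorphism onto $(r_+,\infty)$, and
$$K_c:=W_c(r_c)=\frac{4r_c^2\Delta(r_c)}{(r_c-1)^2}\le4r_c^2 .$$
The functions
$$h_c(r)=\operatorname{sgn}(r-r_c)\big((r^2-c)^2-K_c\Delta\big)^{1/2},\qquad\quad\sigma_c=\frac{h_c}{r^2-c}$$
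are smooth in $(r,c)$ for $r\geq r_+$, and $h_c'(r_c)>0$. Finally, $\sigma_c=-1$ at $r=r_+$, and $\sigma_c$ is smooth in $y=1/r$ at $y=0$, with $\sigma_c=1+O(y^2)$.
\end{lemma}
\begin{proof}
We have $W_c'=2(r-1)(r^2-c)\Delta^{-2}\big(c-\mathfrak c(r)\big)$, where
$$\mathfrak c(r)=r^2-\frac{2r\Delta}{r-1},\qquad\mathfrak c'(r)=-2(r-1)-\frac{2d^2}{(r-1)^2}<0 .$$
Since $\mathfrak c(r_+)=r_+^2$ and $\mathfrak c(r)/r^2\to-1$ at infinity, the claims on $r_c=\mathfrak c^{-1}(c)$ and $K_c$ follow. The function $(r^2-c)^2-K_c\Delta$ has a non-degenerate double zero at $r_c$ and is positive elsewhere on $[r_+,\infty)$, so $h_c$ is smooth. The last claims follow from $\sigma_c^2=1-K_c\Delta/(r^2-c)^2$.
\end{proof}

\subsection{The hyperboloidal foliation}

Let $\sigma=\sigma_{-a^2}$ and $K_*=K_{-a^2}$. Since $\Delta\le r^2$ for $r\ge r_+$, we have $K_*>r_+^2>a^2$. Define $\tau$ and $\tilde\phi$ by
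$$\dr\tau=\dr t-\sigma\frac{r^2+a^2}{\Delta}\dr r,\qquad\quad\dr\tilde\phi=\dr\phi-\sigma\frac a\Delta\dr r ,$$
and let $\omega=(\theta,\tilde\phi)\in\mathbb S^2$. Replacing $\sigma$ by $-1$ or $1$ gives the usual ingoing or outgoing coordinates. By Lemma \ref{pot}, $(\tau,y,\omega)$ differs from these by a smooth change of variables near $\mathcal H^+=\{y=1/r_+\}$ and near $\mathcal I^+=\{y=0\}$, respectively.

Write $p=-E\,\dr\tau+\xi\,\dr y+\eta$ with $\eta\in T^*_\omega\mathbb S^2$, and put
$$D=y^2\Delta,\qquad \Pi=y^2P=(1+a^2y^2)E-ay^2L.$$
Then $\dot r=\Delta p_r=\sigma P-D\xi$, and
\begin{equation}\label{Hreg}
2H=y^2D\xi^2-2\sigma\Pi\xi-\frac{K_*\Pi^2}{(1+a^2y^2)^2}+\mathcal C,\qquad\quad\mathcal C=|\eta|^2-2aEL+a^2E^2\sin^2\theta .
\end{equation}
This is the dual form of the Lorentzian metric $\rho^{-2}g$, which is smooth on $\Sb$. Its value on $\dr\tau$ is $-K_*+a^2\sin^2\theta<0$, so $\Sigma_\tau$ is spacelike up to both boundaries.

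Let $\Pb$ be the null-shell over $\Sb$, and $|p|:=\X\tau>0$. The quotient $\M$ of $\Pb$ by translations in $\tau$ and dilations in $p$ is a compact $5$-manifold with boundary, and $\Pb\simeq\R_\tau\times\R_{\log|p|}\times\M$. We call an object \emph{invariant} if it is preserved by these two groups. We identify invariant sets and functions with their images in $\M$.

We have $\dot y=y^2D\xi-\sigma\Pi$. Hence $\dot y=\Pi\ge0$ on $\mathcal H^+$, and $\dot y=-E=-\Pi\le0$ on $\mathcal I^+$. In both cases equality forces $\mathcal C=0$ by \eqref{Hreg}, and then $E=0$ and $\eta=0$. So the flow crosses the boundary transversally and outwards, except on
$$\G_+=\{r=r_+,\ E=0,\ \eta=0\},\qquad\quad\G_\infty=\{y=0,\ E=0,\ \eta=0\},$$
which are the generators of $\mathcal H^+$ and $\mathcal I^+$. When an orbit crosses the boundary we say that it \emph{exits}. No orbit exits in the past.

\subsection{The flux measure}

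Let $\dr\mu$ be the Liouville measure of $\{H=0\}$. On a hypersurface transverse to $\X$, put $\dr\mathfrak m=|\iota_\X\dr\mu|$. This measure is conformally invariant, and on $\pi^{-1}(\Sigma_\tau)$ it is the measure that defines $\mathbb E$. By Liouville's theorem, it is preserved when one moves along orbits from one transverse hypersurface to another. Let $\gamma_z$ be the orbit through $z\in\pi^{-1}(\Sigma_0)$, parametrised by $\tau$. Every orbit in $\{\tau\ge0\}$ is of this form, so
\begin{equation}\label{liouville}
\mathbb E[F](\tau)=\int_{\pi^{-1}(\Sigma_0)}|F|\big(\gamma_z(\tau)\big)\,\dr\mathfrak m(z),
\end{equation}
where the integrand is $0$ once the orbit has exited.

\subsection{The flow near the generators of the horizon}

Use ingoing coordinates $(v,r,\omega)$, and write $p=-E\,\dr v+\uxi\,\dr r+\eta$. Then $2H=\Delta\uxi^2-2P\uxi+\mathcal C$. Near $\G_+$ we have $\uxi\sim|p|$, and we can solve $H=0$ for $E$. Thus $(v,r,\omega,\underline\zeta=\eta/\uxi,\uxi)$ are coordinates on $\Pb$. Let $O_j$ denote a smooth function on $\M$ that vanishes to order $j$ on $\G_+$. Then $E/\uxi=O_1$, and Hamilton's equations give
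$$\dot r/\uxi=\tfrac12\Delta-\tfrac12\mathcal C/\uxi^2=d(r-r_+)+O_2,\qquad\quad\dot\uxi/\uxi^2=-(r-1)+2rE/\uxi=-d+O_1 .$$
The variables $(\omega,\eta)$ are moved by $\X_{\mathcal C/2}$ and by the axial rotation with speed $a\uxi$. Denoting by $\partial_\phi$ the generator of this rotation on $T^*\mathbb S^2$, we obtain
\begin{equation}\label{Yplus}
Y_+:=\uxi^{-1}\X=(r_+^2+a^2)\partial_v+a\partial_\phi+d\big((r-r_+)\partial_r+\underline\zeta\cdot\partial_{\underline\zeta}-\uxi\partial_{\uxi}\big)+O_1\cdot(\partial_v,\partial_\omega,\uxi\partial_{\uxi})+O_2\cdot(\partial_r,\partial_{\underline\zeta}).
\end{equation}
Let $\mathfrak d_+=(r-r_+)^2+|\underline\zeta|^2$ and $U_+=\{\mathfrak d_+<\varepsilon\}$. For small $\varepsilon$,
\begin{equation}\label{repelH}
Y_+\mathfrak d_+\ge d\,\mathfrak d_+\qquad\text{on the closure of }U_+ .
\end{equation}

\subsection{The flow near the generators of null infinity}

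Near $\G_\infty$ we have $\xi\sim|p|$, and $(\tau,y,\omega,\zeta=\eta/\xi,\xi)$ are coordinates on $\Pb$. We fix a smooth function $w\ge1$ on $\M\setminus\G_\infty$ with
$$w=\big(y^2+|\zeta|^2\big)^{-1/2}\qquad\text{near }\G_\infty .$$
Note that $w\lesssim r$. Let $\Mh$ be obtained from $\M$ by introducing polar coordinates in $(y,\zeta)$, with radius $w^{-1}$. It is a compact manifold with corners, with a new face $\mathcal F=\{w=\infty\}$. The function $\Theta=wy$ is smooth on $\Mh$ and is a defining function of the face over $\mathcal I^+$ other than $\mathcal F$. Near $\mathcal F$, let $\V_\infty$ be the span over $C^\infty(\Mh)$ of
\begin{equation}\label{frame}
w\partial_\tau,\qquad w^{-1}\partial_y,\qquad w^{-1}\partial_\zeta,\qquad\partial_\omega,\qquad\xi\partial_\xi .
\end{equation}
These fields induce a frame of the vector fields on $\Mh$ tangent to $\mathcal F$, together with the two symmetry directions.

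\begin{lemma}\label{scri}
Near $\mathcal F$, we have $2w^2E/\xi\in 1+w^{-1}C^\infty(\Mh)$ and
\begin{equation}\label{Xscri}
\xi^{-1}\X=\partial_\tau+\tfrac12\big(y^2-|\zeta|^2\big)\partial_y+y\,\zeta\cdot\partial_\zeta+\mathbb S_\zeta-y\,\xi\partial_\xi\quad\mod w^{-2}\V_\infty ,
\end{equation}
where $\mathbb S_\zeta$ is the geodesic spray of the unit sphere in the variables $(\omega,\zeta)$.
\end{lemma}
\begin{proof}
Let now $O_j$ denote a smooth function of $(y,\omega,\zeta)$ that vanishes to order $j$ on $\G_\infty$. It belongs to $w^{-j}C^\infty(\Mh)$. Dividing \eqref{Hreg} by $\xi^2$ gives $2E/\xi=y^2+|\zeta|^2+O_3$. Hamilton's equations then give
$$\dot\tau=\xi(1+O_1),\qquad\dot y=\xi\big(y^2-E/\xi+O_3\big),\qquad\dot\xi=\xi^2(-y+O_2).$$
The variables $(\omega,\eta)$ follow the flow of $|\eta|^2/2$, up to an axial rotation with speed $\xi O_2$ and a force of size $E^2=\xi^2O_4$. Substituting $\eta=\xi\zeta$ yields \eqref{Xscri}.
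\end{proof}

We rescale the flow by setting
$$Y=w|p|^{-1}\X,\qquad\text{so that}\quad Y\tau=w .$$
By Lemma \ref{scri}, $Y\in\V_\infty$ near $\mathcal F$. So $Y$ induces a smooth vector field on $\Mh$ tangent to $\mathcal F$, and $Y\log w$ and $Y\log|p|$ are bounded. From \eqref{Xscri} we also get
\begin{equation}\label{Theta}
Y\Theta=-\tfrac12(1-\Theta^2)+O(w^{-1}).
\end{equation}
Hence $Y$ points outwards on all of $\{\Theta=0\}$. Moreover, every orbit in $\mathcal F$ exits, except for the points of the sphere $\mathcal R=\mathcal F\cap\{\Theta=1\}$ of radially incoming directions.

Near $\mathcal R$ we have $w\sim y^{-1}$. In the coordinates $(\tau,y,\omega,\vartheta=\zeta/y,\xi)$, the frame \eqref{frame} may be replaced by $y^{-1}\partial_\tau$, $y\partial_y$, $\partial_\vartheta$, $\partial_\omega$, $\xi\partial_\xi$, and \eqref{Xscri} becomes
\begin{equation}\label{Yinf}
Y_\infty:=(y\xi)^{-1}\X=y^{-1}\partial_\tau+\tfrac12\big(1-|\vartheta|^2\big)y\partial_y+\tfrac12\big(1+|\vartheta|^2\big)\vartheta\cdot\partial_\vartheta+\mathbb S_\vartheta-\xi\partial_\xi\quad\mod y\V_\infty .
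\end{equation}
Let $\mathfrak d_\infty=y+|\vartheta|^2$ and $U_{\mathcal R}=\{\mathfrak d_\infty<\varepsilon\}$. For small $\varepsilon$,
\begin{equation}\label{repelR}
Y_\infty\mathfrak d_\infty\ge\tfrac14\mathfrak d_\infty,\qquad Y_\infty y\ge\tfrac14y,\qquad|Y_\infty\omega|\lesssim\mathfrak d_\infty^{1/2}\qquad\text{on the closure of }U_{\mathcal R}.
\end{equation}

Finally, fix a smooth stationary future-directed vector field $N$, timelike for $r_+\le r<\infty$ and equal to $\partial_t$ for large $r$. By Lemma \ref{scri},
\begin{equation}\label{pN}
w^2|p_N|/|p|\ \text{ is a smooth positive function on }\Mh .
\end{equation}

\section{Weight functions and the trapped set}\label{S3}

\subsection{The trapping weight functions}

On the open set $\mathcal O=\{E>0,\ c<r_+^2\}\subset T^*\Sb$, define $G=\mathcal C-K_cE^2$ and $\psi_\pm=\dot r\pm Eh_c(r)$. We renormalise $\psi_\pm$ by setting
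$$\varphi_+=y^2\psi_+=-y^2D\xi+\Pi(\sigma+\sigma_c),\qquad\quad\varphi_-=\frac{\psi_-}{D}=-\xi+\Pi\,\frac{\sigma-\sigma_c}{y^2D}.$$
By Lemma \ref{pot}, both functions are smooth on $\mathcal O$, including over $\mathcal H^+$ and $\mathcal I^+$. They depend only on $(y,\xi,E,L)$. On $\{\varphi_-=0\}$ we have $\varphi_+=2\Pi\sigma_c$, which vanishes only at $r=r_c$.

\begin{lemma}\label{phipm}
On $\mathcal O$, with $\mu=\frac12\X_{\varphi_-}\varphi_+$,
$$2H=\varphi_+\varphi_-+G,\qquad\quad\X\varphi_\pm=\pm\mu\varphi_\pm .$$
Where $\varphi_+=\varphi_-=0$, the function $\mu$ equals the conserved quantity $\lambda:=Eh_c'(r_c)>0$.
\end{lemma}
\begin{proof}
The first identity follows from \eqref{HBL} and $P^2=E^2h_c^2+K_cE^2\Delta$. The field $\X_G$ annihilates $y$, $\xi$, $E$ and $L$, hence also $\varphi_\pm$. This gives the second identity. In the variables $(r,p_r)$ we have $\psi_\pm=\Delta p_r\pm Eh_c$, so $\X_{\psi_-}\psi_+=2\Delta Eh_c'$. Where $\psi_\pm=0$, we have $2\mu=\Delta^{-1}\X_{\psi_-}\psi_+$.
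\end{proof}

We set
$$\Gamma_-=\Pb\cap\mathcal O\cap\{\varphi_-=0\},\qquad\quad\Gamma=\Gamma_-\cap\{\varphi_+=0\}=\Pb\cap\mathcal O\cap\{r=r_c,\ \dot r=0\}.$$
Both sets are preserved by the flow.

\begin{lemma}\label{Gamma}
The sets $\Gamma_-$ and $\Gamma$ are compact submanifolds of $\M$, of codimension $1$ and $2$, disjoint from $\G_+\cup\G_\infty$. The fibre differentials $\dr_pH$ and $\dr_p\varphi_-$ are linearly independent on $\Gamma_-$. In particular, $\Gamma_-$ is transverse to the fibres of $\Pb\to\Sb$.
\end{lemma}
\begin{proof}
Normalise $E=1$. On $\Gamma_-$ we have $G=0$, so $|L-a\sin^2\theta|\le\sqrt{\mathcal C}=\sqrt{K_c}$. Multiplying by $|a|$,
$$|c+a^2\cos^2\theta|\le|a|\sqrt{K_c}.$$
This fails when $r_c$ is close to $r_+$, because then $c\to r_+^2$ and $K_c\to0$. It also fails for large $r_c$, because then $c\sim-r_c^2$ and $K_c\le4r_c^2$. So $c$ stays in a compact subset of $(-\infty,r_+^2)$. It follows that $L$, $\eta$ and $\xi$ are bounded. This proves compactness, and disjointness holds because $E=0$ on $\G_+\cup\G_\infty$.

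The function $G$ does not depend on $(y,\xi)$. Given a point of $\Gamma_-$, change $(y,\xi)$ so that $\varphi_\pm=0$. At the new point $\dr_pG=2\,\dr_pH$, which is non-zero since the metric is non-degenerate. Hence $\dr_pG\ne0$ at the original point too. There, $2\,\dr_pH=\varphi_+\dr_p\varphi_-+\dr_pG$, while $\partial_\xi\varphi_-=-1$ and $\partial_\xi G=0$. This gives the independence. On $\Gamma$, the differentials of $\varphi_+$ and $\varphi_-$ in $(y,\xi)$ are independent because $\mu\neq0$, and $2\,\dr H=\dr G$ involves neither $\dr y$ nor $\dr\xi$. So $\Gamma$ has codimension $2$.
\end{proof}

We let $\bphi\ge0$ be a function on $\Mh$ that equals $|\varphi_-|/E$ near $\Gamma_-$ and is smooth and positive off $\Gamma_-$.

Near $\Gamma$ we use the rescaled field $Y_\Gamma=E^{-1}\X$, and we put $\bar\lambda=\lambda/E$ and $v_\pm=\psi_\pm/E$. Fix a tubular neighbourhood of $\Gamma$ in $\M$ with normal coordinates $(v_+,v_-)$. Inside it, let $U_\Gamma=\{|v_+|<\varepsilon,\ |v_-|<\varepsilon\}$. By Lemma \ref{phipm},
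\begin{equation}\label{vpm}
Y_\Gamma v_\pm=\pm\big(\bar\lambda+O(\varepsilon)\big)v_\pm\qquad\text{on the closure of }U_\Gamma .
\end{equation}

\subsection{The flow on the trapped set}

Let $\Psi_s$ be the flow of $Y_\Gamma$ on $\Pb$. We measure tangent vectors with an invariant Riemannian metric.

\begin{lemma}\label{shear}
On orbits near $\Gamma$, the function $\cos\theta$ is periodic, with a period that depends smoothly on the conserved quantities. Moreover, $\|\dr\Psi_s|_{T\Gamma}\|\lesssim\langle s\rangle$ for all $s\in\R$.
\end{lemma}
\begin{proof}
Normalise $E=1$. Put $u=\cos\theta$, $\mathsf R=\mathcal C-(L-a)^2$ and $\mathsf A=\mathsf R+L^2-a^2$. Then
$$\dot u^2=\mathsf R-\mathsf Au^2-a^2u^4,\qquad\ddot u=-\mathsf Au-2a^2u^3,\qquad|\eta|^2=\mathsf A+a^2(1+u^2).$$
We claim that $\mathsf A>0$ on $\Gamma$. If $|L|>|a|$, then $\mathsf R=p_\theta^2+\cos^2\theta\,(L^2/\sin^2\theta-a^2)\ge0$, and the claim holds. If $|L|\le|a|$, then $c=-|a||L-a|$ and $|L-a|\le2|a|$. Using $\Delta\le r^2$,
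$$\mathcal C=K_c\ge\frac{\big(r_c^2+|a||L-a|\big)^2}{r_c^2}\ge r_c^2+(L-a)^2 .$$
So $\mathsf R\ge r_c^2>a^2$, which proves the claim. By compactness, $\mathsf A$ has a positive lower bound near $\Gamma$. There, $(u,\dot u)$ is periodic with period
$$T=4\int_0^{\pi/2}\big(\mathsf A+a^2\mathsf u\,(1+\sin^2\alpha)\big)^{-1/2}\dr\alpha ,$$
where $\mathsf u\ge0$ solves $\mathsf A\mathsf u+a^2\mathsf u^2=\mathsf R$. This is a smooth function, also at $\mathsf R=0$.

View $\omega$ and $\eta$ as vectors of $\R^3$. The components along the axis of the orthonormal frame $(\omega,\eta/|\eta|,\omega\times\eta/|\eta|)$ are $(u,\dot u/|\eta|,L/|\eta|)$. After time $T$, these numbers and $|\eta|$ return to their initial values. So $(\omega,\eta)$ has undergone a rotation about the axis, which depends smoothly on the initial point. On $\Gamma$, the variables $(y,\xi)$ are constant. Therefore
$$\Psi_{T(z)}(z)=\mathrm{Rot}_{\alpha_1(z)}\mathrm{Tr}_{\alpha_2(z)}\,z\qquad\text{for }z\in\Gamma,$$
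where $\mathrm{Rot}$ is the axial rotation and $\mathrm{Tr}$ the translation in $\tau$. The functions $\alpha_1:\Gamma\to\R/2\pi\mathbb Z$ and $\alpha_2:\Gamma\to\R$ are smooth, and they are preserved by $\Psi_s$ and by all the symmetries. Hence $\Psi_{jT(z)}(z)=\mathrm{Rot}_{j\alpha_1(z)}\mathrm{Tr}_{j\alpha_2(z)}z$ for $j\in\mathbb Z$. Differentiating in $z$ gives the bound for $s=jT(z)$. The remaining time is at most $\max_\Gamma T$.
\end{proof}

We have $\dot t=(r^2+a^2)P/\Delta+aL-a^2E\sin^2\theta>0$. Let $\langle\sin^2\theta\rangle$ denote the average over one period. Near $\Gamma$ we define the conserved quantity $\bar\nu$, and its minimum on $\Gamma$, by
\begin{equation}\label{nubar}
\bar\nu=\lambda\left(\frac{(r_c^2+a^2)P(r_c)}{\Delta(r_c)}+aL-a^2E\langle\sin^2\theta\rangle\right)^{-1},\qquad\quad\nu_{\min}=\min_\Gamma\bar\nu>0 .
\end{equation}
The function $\bar\nu$ is continuous. On $U_\Gamma$, we have $r-r_c=O(\varepsilon)$ and $\tau-t$ is bounded. So along a $Y_\Gamma$-orbit segment of length $s$ in $U_\Gamma$,
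\begin{equation}\label{clock}
\tau(s)-\tau(0)=\big(\bar\lambda/\bar\nu+O(\varepsilon)\big)s+O(1).
\end{equation}

\subsection{The global dynamics}

\begin{proposition}\label{itinerary}
Let $U_+$, $U_{\mathcal R}$ and $U_\Gamma$ be sufficiently small. There is $S_0$ such that every maximal forward orbit of $Y$ in $\Mh$ consists of the following consecutive pieces, some of which may be absent:
\begin{enumerate}[label=(\roman*)]
\item a piece in $U_+$ or in $U_{\mathcal R}$;
\item a piece of length at most $S_0$, which ends when the orbit enters $U_\Gamma$ or exits;
\item a piece in $U_\Gamma$;
\item a piece of length at most $S_0$, outside $U_\Gamma$, which ends when the orbit exits.
\end{enumerate}
\end{proposition}
\begin{proof}
For given $E$ and $L$, let $W=P^2/\Delta$. The function $q=\sqrt\Delta\,p_r$ satisfies $\dot q=\frac12\sqrt\Delta\,W'$. On $\mathcal O$ we have $W=E^2W_c$, so by Lemma \ref{pot},
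\begin{equation}\label{morawetz}
\X\big((r-r_c)q\big)=\sqrt\Delta\,\Big(q^2+\tfrac12(r-r_c)W'\Big)\ge0 .
\end{equation}

\emph{An orbit that does not exit and is not contained in $\G_+\cup\mathcal R$ converges to $\Gamma$.} By \eqref{repelH} and \eqref{repelR}, such an orbit leaves $U_+\cup U_{\mathcal R}$ and never returns. Exits are transversal, so none of its limit points lies on an orbit that exits. This excludes limit points on the boundary of $\Mh$. Hence the range of $r$ has compact closure $I\subset(r_+,\infty)$. Over $I$ we have $|E|+|L|\lesssim|p|\sim P\lesssim|E|+|L|$. So $P>0$ on $I$, the function $q$ is bounded, and the orbit is complete for $\X$.

If $W'$ had no zero in $I$, then $q$ would be unbounded. So $4rE\Delta=P\Delta'$ at some point of $I$. This forces $E>0$ and $c=\mathfrak c(r)<r_+^2$, which means that the orbit lies in $\mathcal O$. The right side of \eqref{morawetz} is then integrable in time, and it is Lipschitz, so it tends to $0$. Thus $q\to0$ and $r\to r_c$.

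\emph{An orbit that leaves $U_\Gamma$ does not return.} By \eqref{vpm}, orbits enter $U_\Gamma$ at points where $|v_+|<|v_-|=\varepsilon$, and leave at points where $|v_-|<|v_+|=\varepsilon$. The function $v_+^2-v_-^2=4\dot rh_c/E$ has the sign of $(r-r_c)q$. By \eqref{morawetz}, once it is positive it stays positive.

\emph{Conclusion.} Each point of the compact set $\Mh\setminus(U_+\cup U_{\mathcal R})$ exits or reaches $U_\Gamma$ in finite time. Both conditions are open, so this time is bounded by some $S_0$. Since no orbit enters $U_+\cup U_{\mathcal R}$ or returns to $U_\Gamma$, the proposition follows.
\end{proof}

\section{Commutation vector fields}\label{S4}

\subsection{The vector fields tangent to $\Gamma_-$}

\begin{definition}
Let $\V$ be the set of smooth invariant vector fields on $\Pb\setminus\G_\infty$ that are tangent to $\Gamma_-$ and belong to $\V_\infty$ near $\mathcal F$. Let $\mathcal I\subset C^\infty(\Mh)$ be the ideal of functions that vanish on $\Gamma_-$.
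\end{definition}

No tangency to $\mathcal H^+$ or $\mathcal I^+$ is required. The set $\V$ is a Lie algebra and a module over $C^\infty(\Mh)$. It contains $Y$, and
\begin{equation}\label{ideal}
Z\mathcal I\subset\mathcal I,\qquad Zw\in wC^\infty(\Mh),\qquad |Z\bphi|\lesssim\bphi\qquad\text{for }Z\in\V .
\end{equation}
Near every point of $\Mh$ it has a basis of seven fields. Near $\mathcal F$ we take \eqref{frame}. Near $\Gamma_-$ we use $\varphi_-/E$ as one coordinate and multiply the corresponding coordinate field by it. Elsewhere we take any invariant frame. So $\V$ is the space of sections of a vector bundle $\mathsf B$ over $\Mh$, and it is finitely generated.

Let $\mathcal D_k$ be the $C^\infty(\Mh)$-module spanned by products of at most $k$ elements of $\V$. The ordered monomials in a local basis of $\V$ form a local basis of $\mathcal D_k$. Thus $\mathcal D_k$ is the space of sections of a bundle $\mathsf D_k$, and $\mathsf D_k/\mathsf D_{k-1}=\mathrm{Sym}^k\mathsf B$. Locally, $J_kf\sim\sum_i|A_if|$ for any basis $(A_i)$ of $\mathcal D_k$. We also have $[\V,\mathcal D_k]\subset\mathcal D_k$.

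\subsection{The unstable commutator}

We first rescale $\varphi_-$ so that, on $\Gamma_-$, it contracts at the constant rate $\lambda$. On $\{\varphi_-=0\}$, we have $\mu=E\mu_0(y,c)$ for a smooth function $\mu_0$, and $\dot y=-E(1-cy^2)\sigma_c$. The latter vanishes only at $y=1/r_c$. The zero is simple, and $\mu_0=h_c'(r_c)$ there by Lemma \ref{phipm}. Hence
$$\Phi(y,c)=-\int_{1/r_c}^{y}\frac{\mu_0(y',c)-h_c'(r_c)}{(1-cy'^2)\,\sigma_c(y')}\,\dr y'$$
is smooth, and $\X\Phi=\mu-\lambda$ on $\{\varphi_-=0\}$. The function $\tilde\varphi=e^\Phi\varphi_-$ therefore satisfies
\begin{equation}\label{tildephi}
\X\tilde\varphi=-\tilde\mu\tilde\varphi,\qquad\quad\tilde\mu:=\mu-\X\Phi,\qquad\quad\tilde\mu=\lambda\ \text{ on }\{\tilde\varphi=0\}.
\end{equation}
By Lemma \ref{Gamma}, on a conic neighbourhood of $\Gamma_-$ in $T^*\Sb$ there is a stationary vector field $\Xi$, homogeneous of degree $-2$, with $\Xi H=1$ and $\Xi\tilde\varphi=0$.

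\begin{definition}
Let $\chi\in C^\infty(\M)$ be equal to $1$ near $\Gamma_-$ and supported in a small neighbourhood of $\Gamma_-$. We set
$$V=\chi\,\big(\X_{\tilde\varphi}-\tilde\mu\tilde\varphi\,\Xi\big).$$
\end{definition}

Since $\X_{\tilde\varphi}H=\tilde\mu\tilde\varphi$, we have $VH=0$ and $V\tilde\varphi=0$. So $V\in\V$.

\begin{proposition}\label{comm}
Near $\Gamma_-$, there holds $[\X,V]=-\lambda V+\tilde\varphi Z$ with $Z\in\V$. Moreover, $Vv_+\neq0$ on $\Gamma$.
\end{proposition}
\begin{proof}
By \eqref{tildephi}, $[\X,\X_{\tilde\varphi}]=-\tilde\mu\X_{\tilde\varphi}-\tilde\varphi\X_{\tilde\mu}$, and $[\X,\tilde\mu\tilde\varphi\,\Xi]$ vanishes on $\Gamma_-$. Hence $[\X,V]+\lambda V$ vanishes on $\Gamma_-$. It is thus equal to $\tilde\varphi Z$ for a smooth invariant vector field $Z$ on $\Pb$. It remains to see that $Z$ is tangent to $\Gamma_-$. As $V\tilde\varphi=0$,
$$\tilde\varphi\,Z\tilde\varphi=[\X,V]\tilde\varphi=V(\tilde\mu\tilde\varphi)=\tilde\varphi\,V\tilde\mu .$$
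On $\Gamma_-$, the field $V=\X_{\tilde\varphi}$ is tangent to $\{\tilde\varphi=0\}$, so $V\tilde\mu=\X_{\tilde\varphi}\lambda$ there. This vanishes because $\lambda$ depends only on $E$ and $L$. Finally, $V\varphi_+=2e^\Phi\lambda\neq0$ on $\Gamma$.
\end{proof}

Away from $\Gamma_-$, the modules $\mathcal I\V$ and $\V$ coincide locally. By a partition of unity, there are thus $\lambda'\in C^\infty(\Mh)$ and $R'\in\mathcal I\V$ such that every solution satisfies
\begin{equation}\label{Vglobal}
Y(Vf)=-\lambda'Vf+R'f\qquad\text{everywhere.}
\end{equation}
Near $\Gamma$ we have, more precisely,
\begin{equation}\label{Vlocal}
(Y_\Gamma+\bar\lambda)(Vf)=Rf,\qquad R\in\mathcal I\V .
\end{equation}
By \eqref{ideal}, $J_k(Rf)+J_k(R'f)\lesssim\bphi J_{k+1}f$.

\section{Estimates along null geodesics}\label{S5}

From now on we fix $k$, $\delta$, a rate $0<\nu<\min(\delta\nu_{\min},\kappa)$ and a solution $f$. We write
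$$\ee=|p_N|\,\N_kf .$$

\subsection{The commuted equations}

Let $Y'\in\V$ be a locally defined positive multiple of $Y$, and let $(A_i)$ be a local basis of $\mathcal D_j$. Then $[Y',A_i]=\sum_l\mathsf C_{il}A_l$ with $\mathsf C$ smooth on $\Mh$. Since $Y'f=0$,
\begin{equation}\label{jets}
Y'(A_if)=\sum_l\mathsf C_{il}\,A_lf .
\end{equation}
This is a linear differential equation on the dual bundle of $\mathsf D_j$, defined along every orbit in $\Mh$. It is block triangular with respect to the order of the operators. The diagonal blocks of its propagator are the symmetric powers of the block of order one. That block is the transpose of the backward linearised flow of $Y'$ on $\mathsf B$.

\begin{lemma}\label{finite}
Along a $Y$-orbit segment of length at most $S_0$, we have $\ee(s)\lesssim\ee(0)$ and $w(s)\sim w(0)$.
\end{lemma}
\begin{proof}
By \eqref{ideal} and \eqref{pN}, the derivatives along $Y$ of $\log w$, $\log\bphi$ and $\log|p_N|$ are bounded. Gr\"onwall's inequality and \eqref{jets} then bound $J_kf$ and $\bphi^\delta J_{k+1}f$. Commuting \eqref{Vglobal} with $\mathcal D_k$ gives a linear system for the derivatives of $Vf$, with bounded coefficients and a source of size $\bphi J_{k+1}f$. This bounds $J_k(Vf)$.
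\end{proof}

\begin{lemma}\label{subexp}
Let $\Lambda\subset\Mh$ be compact and invariant under $Y'$. Consider a block triangular linear equation along the orbits of $Y'$, with continuous coefficients. Suppose that over $\Lambda$ the diagonal blocks of its propagator grow at most polynomially for $s\geq0$. Then, for each $\varepsilon_0>0$, the propagator is $O(e^{\varepsilon_0s})$ along orbit segments of length $s$ that stay in a small enough neighbourhood of $\Lambda$.
\end{lemma}
\begin{proof}
By Duhamel's formula, the whole propagator grows at most polynomially over $\Lambda$. Choose $s_0$ such that its norm at time $s_0$ is at most $\frac12e^{\varepsilon_0s_0}$ over $\Lambda$. By continuity, the norm is at most $e^{\varepsilon_0s_0}$ near $\Lambda$. Cut the segment into pieces of length $s_0$.
\end{proof}

\subsection{The redshift region}

\begin{proposition}\label{red}
If $U_+$ is small enough, then $\ee(\tau')\lesssim e^{-\nu(\tau'-\tau)}\ee(\tau)$ along every orbit that stays in $U_+$ between the times $\tau$ and $\tau'\geq\tau$.
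\end{proposition}
\begin{proof}
In $U_+$, we have $\ee\sim\uxi\,J_{k+1}f$, and $\mathsf B$ is the tangent bundle of $\Pb$. By \eqref{Yplus}, the flow of $Y_+$ acts on $\G_+$ by translations, rotations and dilations. On the normal bundle of $\G_+$ it acts by $e^{ds}$ times an isometry. The backward linearised flow is thus block triangular with bounded diagonal blocks. Given $\varepsilon_0>0$, Lemma \ref{subexp} gives $J_{k+1}f(s)\lesssim e^{\varepsilon_0s}J_{k+1}f(0)$ in a small enough $U_+$. By \eqref{Yplus}, we may also assume that
$$\uxi(s)\le e^{-(d-\varepsilon_0)s}\uxi(0),\qquad\quad\tau'-\tau\le(r_+^2+a^2+\varepsilon_0)s+O(1).$$
As $\nu<\kappa=d/(r_+^2+a^2)$, it suffices to take $\varepsilon_0$ small.
\end{proof}

\subsection{The far-away incoming region}

Here the weight $p_N$ does not decay, so no loss can be afforded. We put
$$m_0(w)=w^{-1}\log^{-2}(2+w),\qquad\quad m_\beta(w)=w^{\beta-1}\ \text{ for }\beta>0 .$$

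\begin{proposition}\label{far}
If $U_{\mathcal R}$ is small enough, then along every orbit segment in $U_{\mathcal R}\setminus\mathcal F$, and for every $\beta\ge0$,
$$\ee(s)\lesssim\ee(0),\qquad w(s)\lesssim w(0),\qquad\tau(s)-\tau(0)\lesssim w(0),\qquad\int m_\beta(w)\,\dr\tau\lesssim w(0)^\beta .$$
\end{proposition}
\begin{proof}
Parametrise the segment by the flow of $Y_\infty$, with $0\le s\le S$. We have $w\sim y^{-1}$, and \eqref{Yinf} and \eqref{repelR} give $0<\dr\tau\lesssim y^{-2}\dr y$. The last three bounds follow. Since $|p_N|=E$ is conserved, it remains to bound $J_jf$ for $j=k+1$.

Let $z\in\mathcal R$. The field induced by $Y_\infty$ on $\Mh$ vanishes at $z$. So the commutator with $Y_\infty$ acts linearly on the fibre of $\mathsf D_j$ at $z$, with matrix $\mathsf C(z)$. We claim that $e^{s\mathsf C(z)}$ is bounded for $s\ge0$.

Choose two rotations of $\mathbb S^2$ that span the tangent plane at $\omega(z)$, and let $\Omega_1,\Omega_2$ be their lifts to the variables $(\omega,\vartheta)$. Then
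$$Y_\infty,\quad\xi\partial_\xi,\quad\Omega_1,\quad\Omega_2,\qquad\qquad y^{-1}\partial_\tau,\quad\partial_{\vartheta_1},\quad\partial_{\vartheta_2}$$
is a basis of $\V$ near $z$. By \eqref{Yinf}, the commutators of $Y_\infty$ with the first four fields lie in $y\V$. For the last three we have, at $z$,
$$[Y_\infty,y^{-1}\partial_\tau]=-\tfrac12y^{-1}\partial_\tau,\qquad\quad[Y_\infty,\partial_{\vartheta_A}]=-\tfrac12\partial_{\vartheta_A}\quad\mod\Omega_1,\Omega_2 .$$
Hence the eigenvalues of $\mathsf C(z)$ lie in $\{0,-\frac12,-1,\dots\}$. The algebraic multiplicity of $0$ is the number of ordered monomials of degree at most $j$ in the first four fields. These monomials are independent, and their commutators with $Y_\infty$ lie in $y\mathcal D_j$. So they belong to the kernel, the eigenvalue $0$ is semisimple, and the claim follows. The bound is uniform in $z$, because only the explicit part of \eqref{Yinf} contributes to $\mathsf C(z)$, and this part is rotation invariant.

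Now take $z\in\mathcal R$ with the same $\omega$ as the initial point of the segment. By \eqref{repelR}, $\mathfrak d_\infty(s)\le\varepsilon e^{-(S-s)/4}$, and the orbit at time $s$ is within $O(\varepsilon^{1/2}e^{-(S-s)/8})$ of $z$. The matrix in \eqref{jets} is therefore $\mathsf C(z)+O(e^{-(S-s)/8})$. The integral of the error is bounded independently of $S$. Duhamel's formula and Gr\"onwall's inequality give $J_jf(s)\lesssim J_jf(0)$.
\end{proof}

\subsection{The trapping region}

On the closure of $U_\Gamma$, we introduce the singular density
$$\tilde\ee=|p_N|\,|v_+|^{-\delta}J_kf .$$

\begin{proposition}\label{trap}
If $U_\Gamma$ is small enough, then $\ee(\tau')\lesssim e^{-\nu(\tau'-\tau)}\big(\ee(\tau)+\tilde\ee(\tau)\big)$ along every orbit that stays in $U_\Gamma$ between the times $\tau$ and $\tau'\geq\tau$.
\end{proposition}
\begin{proof}
We first examine the linearised flow of $Y_\Gamma$ on $\mathsf B$ over $\Gamma$. The evaluation map $\mathsf B\to T\Pb$ commutes with the flow. Its image is $T\Gamma_-$, and its kernel is spanned by $v_-\partial_{v_-}$. This gives a flow-invariant filtration of $\mathsf B$ with three quotients.
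\begin{itemize}
\item On the kernel the flow acts trivially. Indeed, $[Y_\Gamma,v_-\partial_{v_-}]=v_-Z$ with $Zv_-=v_-^{-1}Y_\Gamma v_--\partial_{v_-}(Y_\Gamma v_-)$. This vanishes on $\Gamma_-$, so the commutator lies in $\mathcal I\V$.
\item On $T\Gamma$ the flow grows at most linearly in both time directions, by Lemma \ref{shear}.
\item On $T\Gamma_-/T\Gamma$ the backward flow contracts, by \eqref{vpm}.
\end{itemize}
So the backward flow on $\mathsf B$ grows at most polynomially, and Lemma \ref{subexp} applies to \eqref{jets}. Let $\varepsilon_0>0$. Using also \eqref{vpm}, for $U_\Gamma$ small and $j\in\{k,k+1\}$,
\begin{equation}\label{three}
J_jf(s)\lesssim e^{\varepsilon_0s}J_jf(0),\qquad\bphi(s)\lesssim e^{-(\bar\lambda-\varepsilon_0)s}\bphi(0),\qquad1\ge|v_+(s)|\ge e^{(\bar\lambda-\varepsilon_0)s}|v_+(0)| .
\end{equation}
The last inequality implies $1\le e^{-\delta(\bar\lambda-\varepsilon_0)s}|v_+(0)|^{-\delta}$. Therefore
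$$\big(J_kf+\bphi^\delta J_{k+1}f\big)(s)\lesssim e^{-(\delta\bar\lambda-2\varepsilon_0)s}\big(|v_+|^{-\delta}J_kf+\bphi^\delta J_{k+1}f\big)(0).$$
Next, for $A\in\mathcal D_k$, equation \eqref{Vlocal} gives
$$(Y_\Gamma+\bar\lambda)(AVf)=\big([Y_\Gamma,A]-[A,\bar\lambda]\big)Vf+ARf .$$
The operator $[A,\bar\lambda]$ has lower order than $A$, so it does not change the diagonal blocks. Since $\bar\lambda$ is constant on orbits, Lemma \ref{subexp}, Duhamel's formula and \eqref{three} yield
\begin{align*}
J_k(Vf)(s)&\lesssim e^{-(\bar\lambda-\varepsilon_0)s}J_k(Vf)(0)+\int_0^se^{-(\bar\lambda-\varepsilon_0)(s-s')}\big(\bphi J_{k+1}f\big)(s')\,\dr s'\\
&\lesssim e^{-(\bar\lambda-2\varepsilon_0)s}\big(J_k(Vf)+\bphi J_{k+1}f\big)(0).
\end{align*}
In $U_\Gamma$ we have $|p_N|\sim E$, which is conserved. We conclude that $\ee(s)\lesssim e^{-(\delta\bar\lambda-2\varepsilon_0)s}(\ee+\tilde\ee)(0)$. By \eqref{clock}, we may assume that $\tau'-\tau\le(\bar\lambda/\nu_{\min}+\varepsilon_0)s+O(1)$. As $\nu<\delta\nu_{\min}$ and $\bar\lambda\gtrsim 1$, it suffices to take $\varepsilon_0$ small.
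\end{proof}

\section{Integrated energy decay without relative degeneration}\label{S6}

We fix the three neighbourhoods small enough for Section \ref{S5} and for Lemma \ref{hardy} below, and then take $S_0$ from Proposition \ref{itinerary}. For $z\in\pi^{-1}(\Sigma_0)$, let $\ee_z(\tau)$ and $w_z(\tau)$ be the values of $\ee$ and $w$ at $\gamma_z(\tau)$, with $\ee_z=0$ after the exit.

If $\gamma_z$ meets $U_\Gamma$, let $\tau_1=\tau_1(z)$ be the infimum of the times $\tau\geq0$ at which it lies in $U_\Gamma$, and put
$$\mathfrak b(z)=(\ee+\tilde\ee)\big(\gamma_z(\tau_1)\big).$$
Otherwise, let $\tau_1$ be the exit time, possibly infinite, and put $\mathfrak b(z)=0$.

\subsection{The estimate along a complete orbit}

\begin{proposition}\label{orbit}
There is $C_0>0$ such that the following holds for every $\beta\ge0$.
\begin{enumerate}[label=(\alph*)]
\item For $0\le\tau\le\tau_1$, we have $w_z(\tau)\lesssim w(z)$ and $\ee_z(\tau)\lesssim\min\big(1,e^{-\nu(\tau-C_0\ell(z))}\big)\ee(z)$. Moreover,
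$$\int_0^{\tau_1}m_\beta(w_z)\,\ee_z\,\dr\tau\lesssim w(z)^\beta\,\ee(z).$$
\item For $\tau>\tau_1$ and up to the exit, we have $w_z(\tau)\lesssim1$ and $\ee_z(\tau)\lesssim e^{-\nu(\tau-\tau_1)}\mathfrak b(z)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We follow the pieces of Proposition \ref{itinerary}, recalling that $Y\tau=w$. On the pieces (iii) and (iv) we have $w\sim1$, and (iv) lasts a bounded time $\tau$. So (b) follows from Proposition \ref{trap} and Lemma \ref{finite}. In the same way, if $z\in U_+$, then (a) follows from Proposition \ref{red} and Lemma \ref{finite}.

Let $z\notin U_+$. Proposition \ref{far} and Lemma \ref{finite} give $w_z\lesssim w(z)$ and $\ee_z\lesssim\ee(z)$ on $[0,\tau_1]$, as well as $\tau_1\lesssim w(z)$. They also give the integral bound, since $w\,m_\beta(w)\lesssim w^\beta$ on the piece (ii).

It remains to prove that $\tau_1\lesssim\ell(z)$, where $\ell=1+w\Theta$. Let $w_0$ be a large constant. If $w(z)\le w_0$ or $\Theta(z)\ge\frac12$, then $w(z)\lesssim\ell(z)$ and we are done. Otherwise, \eqref{Theta} and the boundedness of $Y\log w$ show that $Y\Theta\le-\frac14$ and $w\sim w(z)$ along the orbit. The orbit then exits after a $Y$-time at most $4\Theta(z)$, so $\tau_1\lesssim w(z)\Theta(z)$.
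\end{proof}

\subsection{The Hardy inequality}

\begin{lemma}\label{hardy}
Let $U_\Gamma$ be small enough. For every continuous $\mathfrak a:[0,\infty)\to(0,\infty)$,
$$\int_{\pi^{-1}(\Sigma_0)}\mathfrak a(\tau_1)\,\mathfrak b\,\dr\mathfrak m\lesssim\mathfrak a(0)\,\E_k[f](0)+\int_{\{\gamma_z\text{ meets }U_\Gamma\}}\mathfrak a(\tau_1)\,\ee_z(\tau_1)\,\dr\mathfrak m(z),$$
with a constant independent of $\mathfrak a$.
\end{lemma}
\begin{proof}
Only the contribution of $\tilde\ee$ needs to be estimated.

\emph{Orbits with $\tau_1>0$.} The map $z\mapsto\gamma_z(\tau_1)$ sends the initial points of those that meet $U_\Gamma$ bijectively onto
$$\mathsf S=\{\tau>0,\ |v_-|=\varepsilon,\ |v_+|<\varepsilon\},$$
and it preserves $\dr\mathfrak m$. Each of the two components of $\mathsf S$ is parametrised by $\tau$, $E$, $v_+$ and a point of $\Gamma\subset\M$. By \eqref{vpm} the flow is transverse to $\mathsf S$, so the density of $\dr\mathfrak m$ is comparable to one that does not depend on $v_+$. Since $\delta<1$,
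$$\int_{-\varepsilon}^\varepsilon|v_+|^{-\delta}|F|\,\dr v_+\lesssim\int_{-\varepsilon}^\varepsilon\big(|F|+|\partial_{v_+}F|\big)\,\dr v_+ .$$
We apply this to $F=Af$ with $A\in\mathcal D_k$. On $\mathsf S$ we have $\bphi\sim1$, so $|F|+|\partial_{v_+}F|\lesssim J_{k+1}f\lesssim\N_kf$. Integrating in the other variables gives $\int_{\mathsf S}\mathfrak a\,\tilde\ee\,\dr\mathfrak m\lesssim\int_{\mathsf S}\mathfrak a\,\ee\,\dr\mathfrak m$.

\emph{Orbits with $\tau_1=0$.} The invariant field $\widetilde V=V-(V\tau/w)Y$ is tangent to $\pi^{-1}(\Sigma_0)$. On $\Gamma$ we have $Yv_+=0$, so $\widetilde Vv_+\ne0$ there by Proposition \ref{comm}. Choose a cutoff $0\le\chi_1\in C^\infty(\M)$ equal to $1$ on the closure of $U_\Gamma$, supported near $\Gamma$ where $\widetilde Vv_+\ne0$. We write
$$|v_+|^{-\delta}=\frac{\widetilde V\big(v_+|v_+|^{-\delta}\big)}{(1-\delta)\widetilde Vv_+}$$
and integrate by parts against $\chi_1|F|\,E\,\dr\mathfrak m$. The divergence of $\widetilde V$ is bounded, by homogeneity. Hence
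$$\int_{\pi^{-1}(\Sigma_0)}\chi_1|v_+|^{-\delta}|F|\,E\,\dr\mathfrak m\lesssim\int_{\pi^{-1}(\Sigma_0)\cap\operatorname{supp}\chi_1}\big(|F|+|\widetilde VF|\big)E\,\dr\mathfrak m .$$
Boundary terms at $E=0$ and $E=\infty$ are avoided by inserting a cutoff in $j^{-1}\log E$ and letting $j\to\infty$. For $F=Af$ with $A\in\mathcal D_k$,
$$\widetilde VF=AVf+[V,A]f-(V\tau/w)[Y,A]f ,$$
which is bounded by $J_k(Vf)+J_kf$. So the right side above is $O(\E_k[f](0))$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Lemma \ref{hardy} with $\mathfrak a=1$ and Proposition \ref{orbit}(a) give $\int\mathfrak b\,\dr\mathfrak m\lesssim\E_k[f](0)$. By Proposition \ref{orbit}, for every $\beta\ge0$,
$$\sup_{\tau\ge0}\,w_z^\beta\,\ee_z+\int_0^\infty m_\beta(w_z)\,\ee_z\,\dr\tau\lesssim w(z)^\beta\,\ee(z)+\mathfrak b(z).$$
We integrate in $z$ and use \eqref{liouville} and Fubini's theorem. The case $\beta=0$ is \eqref{iled}, and the case $\beta>0$ is \eqref{iledb}. \qed

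\section{Decay of the energy flux}\label{S7}

\subsection{Proof of Corollary \ref{cordecay}}

Let $\mathfrak a(\tau)=\langle\tau\rangle^n$ and $\mathfrak A=\ell^n$, or let $\mathfrak a(\tau)=e^{\nu\tau}$ and $\mathfrak A=e^{\nu C_0\ell}$. In both cases,
$$\mathfrak a(\tau)\min\big(1,e^{-\nu(\tau-C_0\ell)}\big)\lesssim\mathfrak A\quad\text{for }\tau\ge0,\qquad\quad\mathfrak a(\tau)e^{-\nu(\tau-\tau_1)}\lesssim\mathfrak a(\tau_1)\quad\text{for }\tau\ge\tau_1 .$$
Proposition \ref{orbit} therefore gives
$$\mathfrak a(\tau)\,w_z(\tau)^\beta\,\ee_z(\tau)\lesssim\big(w^\beta\mathfrak A\,\ee\big)(z)+\mathfrak a(\tau_1)\,\mathfrak b(z),\qquad\quad\mathfrak a(\tau_1)\,\ee_z(\tau_1)\lesssim(\mathfrak A\,\ee)(z).$$
By \eqref{liouville} and Lemma \ref{hardy}, $\mathfrak a(\tau)\E_k[f;w^\beta](\tau)\lesssim\E_k[f;w^\beta\mathfrak A](0)$. This is the corollary, with $B=\nu C_0$. \qed

\subsection{Proof of Proposition \ref{sharp}}

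(a) In this proof $\nu>\nu_{\min}$. Let $\varepsilon_0>0$. For $\varepsilon$ small, $f$ has a positive lower bound on $U_\Gamma\cap\{\tau=0,\ 1\le E\le1+\varepsilon\}$. Let $\mathcal W\subset U_\Gamma$ be a neighbourhood of a minimum point of $\bar\nu|_\Gamma$ on which $\bar\nu\le\nu_{\min}+\varepsilon_0$. Consider an orbit that starts in $\mathcal W$ at $\tau=0$. As long as it stays in $U_\Gamma$, \eqref{vpm} and \eqref{clock} show that $|v_-|$ does not increase and that
$$|v_+(\tau)|\le Ce^{\nu\tau}|v_+(0)|,$$
provided that $\varepsilon_0$ and $\varepsilon$ are small. So the orbits with $|v_+(0)|<C^{-1}\varepsilon e^{-\nu\tau}$ are still in $U_\Gamma$ at time $\tau$. Those with $1\le E\le1+\varepsilon$ form a set of measure $\gtrsim e^{-\nu\tau}$. By \eqref{liouville}, $\mathbb E[p_Nf\mathbf 1_{U_\Gamma}](\tau)$ is bounded below by a positive multiple of $e^{-\nu\tau}$. Since $f\ge0$, this flux is bounded above by $\mathbb E[p_Nf](\tau)$ and by a multiple of $\sup_{\Sigma_\tau}r^2\mathrm T[f]_{NN}$.

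(b) We may assume $a\ge0$. There is a unique $r\in(1,3]$ with $a=\frac12\sqrt r\,(3-r)$. Then
$$d=\tfrac12(r-1)\sqrt{4-r},\qquad\Delta(r)=\tfrac14r(r-1)^2,\qquad\kappa=\frac d{2(1+d)} .$$
Take $\theta=\pi/2$, $p_r=p_\theta=0$, $E=1$ and $L=a+r^{3/2}$. We find $c=\frac12r^2(3-r)=\mathfrak c(r)$ and $\mathcal C=r^3=K_c$, so this point lies on $\Gamma$. At this point,
$$\lambda^2=6r^2-2c-K_c=3r^2,\qquad\dot t=\frac{r^2(r+3)}{r-1},\qquad\bar\nu=\frac{\sqrt3\,(r-1)}{r(r+3)} .$$
With $x=r-1\in(0,2]$, the inequality $\bar\nu<\kappa$ is equivalent to
$$(3-x)\big(4+(5-2\sqrt3)x+x^2\big)^2>48 .$$
Since $5-2\sqrt3>\frac32$, the left side is at least $(3-x)(16+12x+8x^2)=48+4x(5+3x-2x^2)$. This exceeds $48$ on $(0,2]$. \qed

\section{Pointwise decay estimates}\label{S8}

The transversality of $\Gamma_-$ allows us to lift every direction of spacetime.

\begin{lemma}\label{lift}
Every smooth stationary vector field $X$ on $\Sb$ is the projection of a smooth invariant vector field $\widehat X$ on $\Pb$ with $\widehat X\in w\V$. If $X$ is a rotation of $\mathbb S^2$, we can take $\widehat X\in\V$.
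\end{lemma}
\begin{proof}
By a partition of unity on $\M$, it suffices to construct $\widehat X$ locally. Near $\Gamma_-$, take any invariant lift and subtract a vertical field so that the result annihilates $\varphi_-/E$. This is possible by Lemma \ref{Gamma}. Near $\G_\infty$, every smooth invariant field belongs to $w\V_\infty$, by \eqref{frame}. The natural lift of a rotation to the variables $(\omega,\zeta)$ belongs to $\V_\infty$. Elsewhere, any invariant lift will do.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corT}]
The fibre measure of the metric $\rho^{-2}g$ is $\dr\bar\mu_x=\rho^2\dr\mu_{\mathcal P_x}$. It is smooth on $\Pb$, and on $\pi^{-1}(\Sigma_\tau)$ we have $\dr\mathfrak m\sim|p|\,\dr\bar\mu_x\,\dr y\,\dr\omega$. Integration by parts in the fibres gives
\begin{equation}\label{ibp}
X\int_{\mathcal P_x}\mathsf h\,\dr\bar\mu_x=\int_{\mathcal P_x}\big(\widehat X+b_X\big)\mathsf h\,\dr\bar\mu_x ,\qquad b_X\in C^\infty(\M).
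\end{equation}
This holds in the sense of distributions as soon as $\mathsf h$ and $\widehat X\mathsf h$ are integrable, as one sees by cutting off in $\log|p|$.

We apply \eqref{ibp} $j$ times to $\mathsf h=f\,p(U_1)p(U_2)$. By Lemma \ref{lift} and \eqref{ideal}, a product of $j$ lifts lies in $w^j\mathcal D_j$. Using $|p|\sim w^2|p_N|$, we get
$$|F|\lesssim\int_{\mathcal P_x}w^j|p|^2J_jf\,\dr\bar\mu_x\lesssim\int_{\mathcal P_x}w^{j+2}|p_N|\,J_jf\,|p|\,\dr\bar\mu_x .$$
Integrating over $\Sigma_\tau$ gives the first estimate.

For the second, we use the embeddings $W^{1,1}\subset L^\infty$ on an interval and $W^{2,1}(\mathbb S^2)\subset L^\infty$. They give
\begin{equation}\label{sob}
\sup_{\Sigma_\tau}|F|\lesssim\sum_{i\le1,\ |I|\le2}\ \int_{\Sigma_\tau}\big|\partial_y^i\Omega^IF\big|\,\dr y\,\dr\omega ,
\end{equation}
where $\Omega^I$ is a product of $|I|$ rotations. By Lemma \ref{lift}, the three additional derivatives cost only one power of $w$.

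For the third, we apply \eqref{ibp} and \eqref{sob} with $\mathsf h=fp_N^2$. By \eqref{pN}, $|A(p_N^2)|\lesssim p_N^2$ for $A\in\mathcal D_3$. The integrands are thus bounded by $w\,p_N^2J_3f\lesssim|p_N||p|\,J_3f$.

Finally, if the data are compactly supported, then all the initial energies in Corollary \ref{cordecay} are finite. Given $\nu<\min(\nu_{\min},\kappa)$, we choose $\delta<1$ with $\nu<\delta\nu_{\min}$ and apply that corollary.
\end{proof}

\begin{thebibliography}{DR10}

\bibitem[ABJ]{ABJ} L. Andersson, P. Blue and J. Joudioux, \emph{Hidden symmetries and decay for the Vlasov equation on the Kerr spacetime}, Comm. Partial Differential Equations 43 (2018); arXiv:1612.09304.

\bibitem[B]{B} L. Bigorgne, \emph{Decay estimates for the massless Vlasov equation on Schwarzschild spacetimes}, Ann. Henri Poincar\'e 24 (2023); arXiv:2006.03579.

\bibitem[BV]{BV} L. Bigorgne and R. Velozo Ruiz, \emph{Relatively non-degenerate integrated decay estimates for massless Vlasov fields on Schwarzschild spacetimes}, J. \'Ec. polytech. Math. 13 (2026), 437--518; arXiv:2501.09730.

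\bibitem[CM]{CM} C. Cederbaum and K. Mosani, \emph{Trapped photon region in the phase space of sub-extremal Kerr--Newman and Kerr--Sen spacetimes}, arXiv:2602.04502.

\bibitem[DR09]{DR09} M. Dafermos and I. Rodnianski, \emph{The red-shift effect and radiation decay on black hole spacetimes}, Comm. Pure Appl. Math. 62 (2009).

\bibitem[DR10]{DR10} M. Dafermos and I. Rodnianski, \emph{A new physical-space approach to decay for the wave equation with applications to black hole spacetimes}, arXiv:0910.4957.

\bibitem[D]{D} S. Dyatlov, \emph{Asymptotics of linear waves and resonances with applications to black holes}, Comm. Math. Phys. 335 (2015); arXiv:1305.1723.

\bibitem[DG]{DG} S. Dyatlov and C. Guillarmou, \emph{Pollicott--Ruelle resonances for open systems}, Ann. Henri Poincar\'e 17 (2016).

\bibitem[GL]{GL} S. Gou\"ezel and C. Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems 26 (2006).

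\bibitem[HK]{HK} G. Holzegel and C. Kauffman, \emph{The wave equation on subextremal Kerr spacetimes with small non-decaying first order terms}, arXiv:2302.06387.

\bibitem[M23]{M23} G. Mavrogiannis, \emph{Morawetz estimates without relative degeneration and exponential decay on Schwarzschild--de Sitter spacetimes}, Ann. Henri Poincar\'e 24 (2023).

\bibitem[M25]{M25} G. Mavrogiannis, \emph{Relatively non-degenerate integrated decay estimates on subextremal Kerr de Sitter}, arXiv:2503.22090.

\bibitem[Me]{Me} R. B. Melrose, \emph{The Atiyah--Patodi--Singer index theorem}, A K Peters, 1993.

\bibitem[PO]{PO} C. F. Paganini and M. A. Oancea, \emph{Smoothness of the future and past trapped sets in Kerr--Newman--Taub--NUT spacetimes}, arXiv:1710.02403.

\bibitem[T]{T} M. Taylor, \emph{The global nonlinear stability of Minkowski space for the massless Einstein--Vlasov system}, Ann. PDE 3 (2017).

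\bibitem[Va]{Va} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces}, Invent. Math. 194 (2013).

\bibitem[VR]{VR} R. Velozo Ruiz, \emph{Stability of Schwarzschild for the spherically symmetric Einstein--massless Vlasov system}, doctoral work, University of Cambridge; see the account in \cite[Section 1.1]{BV}.

\bibitem[W]{W} M. Weissenbacher, \emph{Decay and non-decay for the massless Vlasov equation on subextremal and extremal Reissner--Nordstr\"om black holes}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem[WZ]{WZ} J. Wunsch and M. Zworski, \emph{Resolvent estimates for normally hyperbolic trapped sets}, Ann. Henri Poincar\'e 12 (2011).

\end{thebibliography}

\end{document}
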